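\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\title{On the Separable $p$-Power Torsion of Drinfeld Modular Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\theoremstyle{plain}
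\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mytheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a global function field of characteristic $p$, with separable closure $K^s$. We prove that every $K^s$-rational point of $p$-power order on the Jacobian of a Drinfeld modular curve $X(\n)$ or $X_1(\n)$ is cuspidal, for every level $\n$. For $X_0(\n)$ over $\F_q(T)$, the same statement holds if and only if $\n$ is a prime power or cube-free. The main tool is a rigidity theorem for $\F_p$-valued measures on Lubin--Tate torsion points.
\end{abstract}

\section{Introduction}
\subsection{Notation}
\begin{tabular}{p{0.13\textwidth}p{0.77\textwidth}}
$K$ & = a global function field with constant field $\F_q$ of characteristic $p$\\
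$A$ & = the ring of functions regular outside a fixed place $\infty$\\
$\mathbb{C}_\infty$, $\Omega$ & = the completed algebraic closure of $K_\infty$, and $\mathbb{C}_\infty-K_\infty$\\
$K^s$ & = the separable closure of $K$ in $\mathbb{C}_\infty$\\
$K_w$, $O_w$ & = the completions of $K$ and $A$ at a prime $w$ of $A$\\
$G_w$, $N_w$ & = $\SL_2(K_w)$ and its upper unipotent subgroup\\
$\partial$ & = a nonzero derivation of $K$, extended to the completions of $K$ and to their separable closures\\
$|\n|$ & = the order of $A/\n$\\
$H_p$ & = the $p$-primary torsion subgroup of an abelian group $H$
\end{tabular}

\subsection{Motivation}
Ogg conjectured, and Mazur \cite{Ma} proved, that the rational torsion of $J_0(N)$ comes from the cusps when $N$ is prime. Najman, Nie, Wei, Zhu and Zou \cite{NNWZZ} have recently proved this for all $N$; they also report an announcement by Laurent.

We turn to function fields. Let $P\subset K^2$ be a projective $A$-module of rank $2$ and $\Gamma\subset\GL(P)$ a congruence subgroup. Let $X_\Gamma$ be the compactification of $Y_\Gamma=\Gamma\backslash\Omega$, and $J_\Gamma$ its Jacobian. The differences of cusps generate a subgroup $\CC_\Gamma\subset J_\Gamma(K^s)$, which is finite by \cite{Ge00}. We write $\Gamma(\n)$, $\Gamma_1(\n)$ and $\Gamma_0(\n)$ for the stabilizers of a basis of $P/\n P$, of its second vector, and of the line spanned by that vector.

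For $A=\F_q[T]$ and $\Gamma=\Gamma_0(\n)\subset\GL_2(A)$, the curve is defined over $K$, and we write $X_0(\n)$, $J_0(\n)$ and $\CC_\n$. Let $\CC(\n)\subset\CC_\n$ be the group of classes of Galois-stable cuspidal divisors of degree $0$.

\begin{conj}[{\cite[conj. 1.2]{Ho1}}]\label{ogg}
For all $\n\subset\F_q[T]$, we have $\CC(\n)=J_0(\n)(K)_{\mathrm{tors}}$.
\end{conj}

\begin{thm}[P\'al \cite{Pal}, Papikian and Wei \cite{PW1,PW2}, Ho \cite{Ho2}]
The conjecture holds if $\n$ is prime, $T^3$ or $T^2(T-1)$. Its prime-to-$q(q-1)$ part holds if $\n$ is square-free or a prime power.
\end{thm}

At composite level the prime $p$ has been largely out of reach. For square-free $\n$, it is treated in \cite{PW2} when $\deg(\n/\p)\leq 2$ for some prime $\p\mid\n$. Yet Ho's computation \cite{Ho1} shows that most of $\CC(\p^r)$ is $p$-primary when $r$ is large.

We show that at $p$ much more than conjecture \ref{ogg} is true. Since $J_\Gamma$ is ordinary, $J_\Gamma(\overline{K})_p$ is as large as possible. The natural question is which of these points are \emph{separable} over $K$. For general abelian varieties, finiteness results are due to Voloch \cite{Vo} and R\"ossler \cite{Ro}. A non-isotrivial elliptic curve has a separable point of order $p$ exactly when its $j$-invariant is a $p$-th power, and this condition was studied for strong Weil curves in \cite{Pa,Sch}. Our result is the following.

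\begin{mytheorem}[Theorems \ref{main1} and \ref{main2}]\leavevmode
\begin{enumerate}
\item Let $K$, $\infty$, $P$ and $\n$ be arbitrary. If $\Gamma=\Gamma(\n)$ or $\Gamma_1(\n)$, or if $\Gamma=\Gamma_0(\n)$ with $\n$ cube-free, then
$$J_\Gamma(K^s)_p=(\CC_\Gamma)_p.$$
\item Let $A=\F_q[T]$. Then $J_0(\n)(K^s)_p=(\CC_\n)_p$ if and only if $\n$ is a prime power or cube-free.
\end{enumerate}
\end{mytheorem}

\begin{Rem}\leavevmode
\begin{enumerate}
\item For any congruence subgroup $\Gamma\supset\Gamma(\n)$, every point of $J_\Gamma(K^s)_p$ becomes cuspidal on $X_{\Gamma(\n)}$.
\item Completions of $K$ are separable over $K$. So in the cases of equality, the $p$-power torsion over every completion is cuspidal too.
\item For square-free $\n\subset\F_q[T]$ we have $(\CC_\n)_p=0$ by \cite[prop. 1.5]{PW2}. Hence $J_0(\n)$ has no point of order $p$ over $K^s$.
\end{enumerate}
\end{Rem}

We prove nothing about torsion of order prime to $p$. Descending to $K$ gives the following by-product.

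\begin{cor}\label{rational}
For $A=\F_q[T]$ and every $\n$, we have $J_0(\n)(K)_p=\CC(\n)_p$.
\end{cor}

\subsection{Idea of the proof}
A point whose $p$-th multiple is cuspidal gives a modular function $f$ with divisor divisible by $p$ on $\Omega$. The residues of $df/f$ form an $\F_p$-valued measure $\mu_f$ on $\PP^1(K_\infty)$. We must show that $\mu_f$ is the measure of a modular unit.

As in \cite{NNWZZ}, we use the Eichler--Shimura relation at the good primes and translations at the bad primes. There are two new difficulties. Fourier expansions are not available with coefficients in $\F_p$. Moreover, the field of definition of $f$ is unknown, so there is no given Eisenstein ideal that annihilates the point.

We first remove the good Euler factors from $\mu_f$. What remains is a limit of measures on the torsion points of a Drinfeld module of rank one. Separability enters through the derivation $\partial$ of the \emph{coefficients}: the expansion of $\partial f/f$ has bounded denominators. Our rigidity result, lemma \ref{rigid}, deduces from this that suitable differences of translates of the remaining measure have finite support. The corresponding differences of $\mu_f$ therefore come from Siegel units. An argument familiar from Kirillov models, together with Moore's theorem on central extensions of $G_w$, gives the same conclusion for $\mu_f$.

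\section{Preliminaries}
\subsection{Connection with measures}
We use the basic theory in \cite{Dr,Ge86,GR}. The curves $X_\Gamma$, their cusps and the coverings between them are defined over $K^s$. For non-constant $n\in A$, let $\Gamma_n\subset\SL_2(A)$ be the principal congruence subgroup, with curves $Y_n\subset X_n$. Every $\Gamma$ contains some $\Gamma_n$. For a row vector $u=(u_1,u_2)$ put $u\cdot z=u_1z+u_2$, and for $u\in K^2-P$ put
$$e_u(z)=(u\cdot z)\prod_{0\neq u'\in P}\Bigl(1+\frac{u\cdot z}{u'\cdot z}\Bigr).$$
These are the division points of the Drinfeld module $\Phi$ with lattice $P\cdot z$. Their ratios are modular units defined over $K^s$. For $P=A^2$, the ratios with indices in $n^{-1}P$ generate the coordinate ring of $Y_n$. Indeed, the $n$-division points determine $\Phi_n$, and the coefficients of each $\Phi_b$ are polynomials over $K$ in those of $\Phi_n$.

A \emph{measure} is a finitely additive $\F_p$-valued function on compact open sets. Since translations have order $p$,
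\begin{equation}\label{ball}
\begin{gathered}
\text{a measure on $K_\infty$ invariant under translation by $b\neq0$}\\
\text{vanishes on every closed ball of radius at least $|b|_\infty$.}
\end{gathered}
\end{equation}

\begin{defn}
A function $f\in K^s(X_\Gamma)^\times$ is \emph{admissible} if $\dv f=pD+Z$, where $D$ is a divisor defined over $K^s$ and $Z$ is supported on the cusps. Then $df/f$ is holomorphic on $\Omega$. Its residues on annuli define a $\Gamma$-invariant measure $\mu_f$ on $\PP^1(K_\infty)$ of total mass $0$.
\end{defn}

For a unit, $\mu_f$ is the van der Put transform modulo $p$.

By Hayes \cite{Ha}, there is a $\xi$, separable over $K_\infty$, with the following property. The Drinfeld module $\rho$ with lattice $\xi A$ has integral coefficients and unit leading coefficients, in a finite extension of $K$ unramified outside $\infty$. Let $\exp_A$ be the exponential function of $A$, and put
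$$M=K_\infty/nA,\qquad e(z)=\xi\exp_A(z/n).$$
The coordinate $x=e(z)$ identifies $\Omega/nA$ with $\mathbb{A}^1-e(M)$, and $1/x$ is a parameter at the cusp $\infty$ of $X_n$. We regard $nA$-periodic measures on $K_\infty$ as measures on $M$.

\begin{lem}\label{moments}\leavevmode
\begin{enumerate}
\item Let $f$ be admissible on $X_n$. The moments $\int_M e^N d\mu_f$ and $\int_M e^N\partial e\,d\mu_f$, $N\geq0$, lie in $K^s$ and are bounded at each finite place of $K^s$.
\item If $f$ is admissible on $X_\Gamma$ and $\mu_f=0$, then $f=ch^p$ with $c\in K^s$ and $h\in K^s(X_\Gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\partial$ act on Laurent series in $1/x$ through their coefficients. We claim that
\begin{equation}\label{cauchy}
\frac1f\frac{df}{dx}=\int_M\frac{d\mu_f(y)}{x-e(y)},\qquad
\frac{\partial f}{f}=\text{const.}-\int_M\frac{\partial e(y)}{x-e(y)}\,d\mu_f(y).
\end{equation}
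Choose a finite separable extension $L$ of $K_\infty(\xi)$ over which $f$ and $D$ are defined. Cover $e(M)$ by disjoint open discs of a small radius $\delta$, with centres $e(y_i)$. On their complement in $\PP^1$, the pull-back of $D$ is cut out, away from $\infty$, by some $h\in L(x)$. The description of units on such an affinoid \cite[ch. 2]{FP} gives
$$f=c\,h^p(1+\epsilon)\prod_i(x-e(y_i))^{m_i},\qquad \epsilon=\sum_i\sum_{k\geq1}\frac{b_{ik}}{(x-e(y_i))^k},\quad |b_{ik}|<\delta^k.$$
Here $m_i\bmod p$ is the measure of the $i$-th disc. As $\delta\to0$, each coefficient of $\epsilon\in L[[1/x]]$ tends to $0$. Both derivations kill $h^p$, and $\partial$ is continuous on $L$. This proves (\ref{cauchy}).

Let $R$ be the union of the rings $K\otimes_AB((1/x))$, where $B$ is the integral closure of $A$ in a finite separable extension. It is stable under $\partial$ and $d/dx$. For $u\in n^{-1}A^2-A^2$ we have
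$$\xi e_u=X_u\prod_{0\neq c\in A}\Bigl(1-\frac{X_u}{\rho_{nc}(x)}\Bigr),\qquad X_u=\rho_{nu_1}(x)+e(nu_2).$$
This is a unit of $R$, so $\mathcal{O}(Y_n)\subset R$. Locally on $Y_n/K^s$, the function $f$ is a unit times a $p$-th power. Hence its \emph{absolute} logarithmic differential lies in the projective module $\Omega^1_{\mathcal{O}(Y_n)/\F_p}$, and is a finite sum $\sum h_i\,dh_i'$ with $h_i,h_i'\in\mathcal{O}(Y_n)$. So both left sides in (\ref{cauchy}) lie in $R$, which proves (1).

If $\mu_f=0$, then $df=0$ by (\ref{cauchy}), and $f$ is a $p$-th power over $\overline K$. The divisor $D+Z/p$ is then principal over $\overline K$, hence over $K^s$. This proves (2).
\end{proof}

\subsection{Formal measures}\label{formal}
Let $V$ be an $\F_p$-vector space and $I\subset\F_p[V]$ the augmentation ideal. A \emph{formal measure} on $V$ is an element of $\varprojlim_k\F_p[V]/I^k$. A \emph{monomial of degree $k$} is a product of $k$ additive functions from $V$ to a field of characteristic $p$. It is killed by $I^{k+1}$, so its integral against a formal measure is a finite sum. Conversely, an element killing all $\F_p$-valued monomials of degree at most $k$ lies in $I^{k+1}$. For a finite subgroup $H\subset V$ we put
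$$[H]=\sum_{y\in H}[y]\in I^{(p-1)\dim H}.$$
Products of measures are always convolutions.

A formal measure on a subgroup of $M$ defines a measure on $M$, with the same integrals of continuous monomials. It is determined by that measure, because linear forms on a finite subgroup extend continuously to $M$.

We now state the key lemma. Let $O=\F_Q[[\varpi]]$ and $\partial=d/d\varpi$. Let $V\subset\F_Q((\varpi))^s$ be the torsion of the Lubin--Tate $O$-module $[\varpi](x)=\varpi x+x^Q$. Put $V_j=V[\varpi^j]$, and $U_c=1+\varpi^cO$ for $c\geq1$. A formal measure $\nu$ on $V$ is \emph{bounded} if the elements $\int x^N\partial x\,d\nu$, $N\geq0$, are bounded.

\begin{lem}\label{rigid}
Let $\nu$ be a bounded, $U_c$-invariant formal measure on $V$. Then $([y]-1)\nu\in\F_p[V_{j+c}]$ for every $y\in V_j$.
\end{lem}

The proof is given in section \ref{lemmas}.

\subsection{Eisenstein measures and Siegel units}\label{eis}
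Let $S$ be a non-empty finite set of primes such that the ring $A_S$ of $S$-integers is principal and $P\otimes A_S=A_S^2$. Write $K_S$, $O_S$, $P_S$ and $G_S$ for the products of the local objects over $w\in S$. Let $E=A_S^\times=\F_q^\times\times E'$; the valuations embed $E'$ in $\Z^S$ with finite index.

Let $\Sc=\bigotimes_{w\in S}\Sc_w$ be the space of locally constant, compactly supported functions $K_S^2\to\F_p$. Matrices act by $(\gamma\phi)(u)=\phi(u\gamma)$. We write $\Sc_E$ for the coinvariants under the scalars $E$.

Let $\VV$ be the space of measures on $\PP^1(K_\infty)$ that are invariant under $\Gamma_n$ for some $n\in A\cap E$. The action of the dense subgroup $\SL_2(A_S)\subset G_S$ extends to a smooth action of $G_S$ on $\VV$. Since $\Gamma_n$ moves $\infty$, an element of $\VV$ is determined by its restriction to $K_\infty$. Let $M_w=K_w/nO_w$ be the $w$-primary torsion of $M$, and $M_S=\bigoplus_{w\in S}M_w$. On the $nA$-periodic elements of $\VV$, the group $N_w$ acts through translations by $M_w$. So (\ref{ball}) gives $\VV^{G_w}=0$.

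For $\phi\in\Sc$ define
$$\EE(\phi)=\sum_{0\neq(c,d)\in A_S^2}\phi(c,d)\,[-d/c],$$
summed in the order of increasing $\|(c,d)\|$, for an ultrametric norm on $K_\infty^2$. On a given compact open set, the terms of large norm cancel along the cosets of any nonzero period of $\phi$. Thus the sum stabilizes and does not depend on the norm. We obtain a $G_S$-equivariant map $\EE:\Sc_E\to\VV$. The total mass of $\EE(\phi)$ is $-\phi(0)$.

Fix a non-constant $a\in A\cap E$. For $0\neq u\in A_S^2/P$ define a Siegel unit (cf. \cite{KL}) by
$$g_u=\prod_{0\neq u'\in a^{-1}P/P}e_{u'}/e_u.$$
Write $1_u$ for the indicator function of $u+P_S$. By the product defining $e_u$, the measure of $e_{u'}/e_u$ is $\EE(1_{u'}-1_u)$. Since $\EE$ is invariant under $a$, the measure of $g_u$ is $(1-|a|^2)\EE(1_u)=\EE(1_u)$. If $\phi(0)=0$, choose $\epsilon\in E$ such that $\phi$ is $\epsilon P_S$-periodic, and put
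\begin{equation}\label{gphi}
g_\phi=\prod_ug_u^{\phi(\epsilon u)},\qquad\text{so that}\qquad\mu_{g_\phi}=\EE(\phi).
\end{equation}
The exponents are taken in $\{0,\dots,p-1\}$. For $\gamma\in\GL(P)$ we have $g_\phi\circ\gamma^{-1}=g_{\gamma\phi}$.

Call a closed subgroup $\KK_w\subset\GL(P_w)$ \emph{good} if every locally constant homomorphism $\KK_w\to\F_p$ that kills the elements with eigenvalue $1$ is zero.

\begin{lem}\label{descent}\leavevmode
\begin{enumerate}
\item For $S'\subset S$, the space $\bigotimes_{w\in S'}\Sc_w$ is free over the group ring of any subgroup of $E$ that the valuations embed in $\Z^{S'}$.
\item If $\KK=\prod_{w\in S}\KK_w$ with all $\KK_w$ good, then $\Sc^\KK\to(\Sc_E)^\KK$ is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
Restriction to the shells $w^jP_w-w^{j+1}P_w$ gives an exact sequence
\begin{equation}\label{shell}
0\to\bigoplus_{j\in\Z}\F_p\,1_{w^jP_w}\to\Sc_w\to\bigoplus_{j\in\Z}C^\infty(w^jP_w-w^{j+1}P_w)/\F_p\to0.
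\end{equation}
Scalars shift the gradings by their valuation. So a tensor product over $S'$ has a finite filtration with $\Z^{S'}$-graded quotients. A subgroup as in (1) permutes the degrees freely, which proves (1).

Suppose that a function $h$ on a shell is $\KK_w$-invariant modulo constants. Then $\gamma\mapsto\gamma h-h\in\F_p$ is a homomorphism killing the elements with eigenvalue $1$, so $h$ is invariant. Hence (\ref{shell}) remains exact on $\KK_w$-invariants.

Let $F_i$ be the resulting filtration of $\Sc$. We have $F_i/F_{i-1}\cong\F_p[E']\otimes B_i$ for $\KK$-modules $B_i$. The $(F_i)_{E'}$ therefore filter $\Sc_{E'}$ with quotients $B_i$, and each map $F_i^\KK\to B_i^\KK$ is surjective. Induction on $i$ proves (2) for $E'$. Averaging over $\F_q^\times$ gives it for $E$.
\end{proof}

The next lemma is also proved in section \ref{lemmas}. Cohomology is continuous, with discrete coefficients.

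\begin{lem}\label{cohomology}
For $w\in S$, we have $H^0(G_w,\Sc_E)=H^1(G_w,\Sc_E)=0$.
\end{lem}

In the sums below, $\dd$ runs over the nonzero ideals of $A$ prime to $S$. Let $m\in A$ have $S$ as its set of prime divisors.

\begin{lem}\label{criterion}\leavevmode
\begin{enumerate}
\item The map $\EE:\Sc_E\to\VV$ is injective.
\item Let $\mu\in\VV$ be $\Gamma_n$-invariant, $n\in A\cap E$. Suppose that for each choice of $y_w\in M_w$,
$$\prod_{w\in S}([y_w]-1)\,\mu=\sum_\dd[M[\dd]]\,\nu_\dd$$
on $M$, where $\nu_\dd\in\F_p[M_S]$ depends only on the ray class of $\dd$ modulo $m$. Then $\mu\in\EE(\Sc)$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $G_w$ is generated by $N_w$ and any open subgroup. Applying this to one prime at a time, we obtain:
\begin{quote}
$(*)$ Let $\Pi$ be a smooth $G_S$-module with $\Pi^{G_w}=0$ for all $w\in S$. If $x\in\Pi$ and $\prod_w(n_w-1)x=0$ for all $n_w\in N_w$, then $x=0$.
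\end{quote}

Suppose that $\phi$ is supported in $K_S^\times\times K_S$. Choose $n$ such that $\phi(c,-cy)$ is $nO_S$-periodic in $y$. If $cA_S=\dd A_S$, then $c^{-1}A_S/nA=M[\dd]\oplus M_S$. Summing over $d$ first, we find
\begin{equation}\label{expansion}
\EE(\phi)=\sum_\dd[M[\dd]]\,\nu_\dd,\qquad \nu_\dd=\sum_{cA_S=\dd A_S}\ \sum_{y\in M_S}\phi(c,-cy)\,[y]\in\F_p[M_S].
\end{equation}

For (1), observe that every $\prod_w(n_w-1)\phi$ is supported in $K_S^\times\times K_S$. By $(*)$ and lemma \ref{cohomology}, it suffices to treat such a $\phi$ with $\EE(\phi)=0$. Suppose that some $\nu_\dd$ is nonzero, and take $\dd$ minimal for divisibility. For each $v^j\,\|\,\dd$, choose linear forms on the $v$-primary torsion of $M$ that restrict to a basis of the dual of $M[v^j]$. The product of the $(p-1)$-th powers of all these forms has integral $\pm1$ against $[M[\dd]]$. It has integral $0$ against $[M[\dd']]$ if $\dd'\nmid\dd$. Multiplying it by arbitrary monomials on $M_S$ gives $\nu_\dd=0$, a contradiction.

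So all $\nu_\dd$ vanish. By density of $A_S$ in $K_S$, we get $\sum_{\epsilon\in E}\phi(\epsilon u)=0$ for all $u\in K_S^\times\times K_S$. As $E$ acts freely on $K_S^\times$ with a compact open fundamental domain, $\phi$ is zero in $\Sc_E$.

For (2), choose a representative $\dd_0$ of each ray class and a generator $c_0$ of $\dd_0A_S$. Define $\phi$ by
$$\phi(c,-cy)=\sum_{\dd_0}1_{c_0(1+mO_S)}(c)\,\nu_{\dd_0}(\{y\}).$$
The elements of $A_S\cap c_0(1+mO_S)$ correspond bijectively to the ideals in the class of $\dd_0$. So (\ref{expansion}) shows that $\prod_w([y_w]-1)\mu=\EE(\phi)$. By (1), lemma \ref{cohomology} and $\VV^{G_w}=0$, the module $\VV/\EE(\Sc)$ has no $G_w$-invariants. Now apply $(*)$.
\end{proof}

\section{Main Theorem}
\subsection{The measure of an admissible function}

\begin{thm}\label{eisenstein}
Given $n$, there is a set $S$ as in section \ref{eis}, containing any prescribed finite set of primes, such that $\mu_f\in\EE(\Sc)$ for every admissible $f$ on $X_n$.
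\end{thm}

\begin{proof}
\emph{Step 1: Hecke operators.} The curve $Y_n$ is a geometric component of the moduli scheme $\mathbf{Y}/K$ of Drinfeld modules with full level $n$. Over $K_\infty$, this scheme is uniformized by $\GL_2(K)\backslash\Omega\times\GL_2(\mathbb{A}_f)/\KK(n)$, where $\KK(n)$ is the adelic principal congruence subgroup.

Let $W$ be the group of differentials $df/f$ on $\mathbf{Y}_{K^s}$, with $f$ admissible on each component. Logarithmic differentials with poles only at the cusps form a finite group, so $W$ is finite. For $\omega\in W$, let $\mu_\omega(g)$ be its residue measure on $\Omega\times\{g\}$. Then $\mu_\omega(\gamma gk)=\gamma_*\mu_\omega(g)$ for $\gamma\in\GL_2(K)$ and $k\in\KK(n)$. For a prime $v\nmid n$ with uniformizer $\varpi_v$, the Hecke operators $T_v$ and $\langle v\rangle$ act on $W$, and
$$\mu_{T_v\omega}(g)=\mu_\omega\bigl(g\mat100{\varpi_v}\bigr)+\sum_{b\bmod v}\mu_\omega\bigl(g\mat{\varpi_v}b01\bigr),\qquad\mu_{\langle v\rangle\omega}(g)=\mu_\omega(g\varpi_v).$$

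We use Drinfeld's congruence relation \cite{Dr}. At a generic point in characteristic $v$, one of the $|v|+1$ cyclic $v$-isogenies reduces to Frobenius, and the other $|v|$ reduce to its dual. In the norm of $f$ along $T_v$, the first contributes a factor with zero differential. The others together contribute the transform of $f$ by Frobenius on its coefficients, up to a central operator. Reduction is injective on the finite set $W$ for almost all $v$. Hence, for almost all $v$,
$$T_v=\sigma_v\langle v\rangle^j\quad\text{on }W,$$
where $\sigma_v$ is a Frobenius element and $j$ is a fixed integer depending on the normalization.

By Chebotarev's theorem, Galois acts on $W$ through an abelian quotient. The decomposition group at $\infty$ acts trivially, because $\omega$ is determined by its residues, which lie in $\F_p$. By class field theory, there is a multiple $m$ of $n$ such that $v\mapsto T_v$ and $v\mapsto\langle v\rangle T_v^{-2}$, for $v\nmid m$, extend to homomorphisms $\chi$ and $\psi$ from the ray class group modulo $m$ to $\operatorname{Aut}(W)$. We may replace $m$ by any multiple. Let $S$ be its set of prime divisors.

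\emph{Step 2: removing the Euler factors.} For a fractional ideal $\dd$ prime to $S$, let $\alpha_\dd(\omega)$ be the restriction to $K_\infty$ of $\mu_{\chi(\dd)^{-1}\omega}(\diag(1,\dd))$. Here $\dd$ is represented by an idele with components $1$ at $S$. This measure is $n\dd^{-1}$-periodic. The formula for $T_v$ becomes
\begin{equation}\label{hecke}
\alpha_\dd(\omega)-\alpha_{\dd v}(\omega)=\Tr\alpha_{\dd/v}(\psi(v)\omega),
\end{equation}
where $\Tr$ is the sum of the translates by $n\dd^{-1}/nv\dd^{-1}$.

By Riemann--Roch and (\ref{ball}), $\alpha_\dd$ vanishes on a given ball when $\deg\dd$ is large. So we may define
$$\beta_\dd=\sum_\ee(-1)^{\#\{v\mid\ee\}}\alpha_{\dd\ee},$$
where $\ee$ runs over the square-free ideals prime to $S$. Pair $\ee$ with $\ee v$, and note that $\Tr\alpha_{\dd\ee}=|v|\alpha_{\dd\ee}=0$. Then (\ref{hecke}) gives $\beta_\dd(\omega)=\Tr\beta_{\dd/v}(\psi(v)\omega)$. Put $\nu_\omega=\beta_A(\omega)$, a measure on $M$. For integral $\dd$ we get $\beta_\dd(\omega)=[M[\dd]]\nu_{\psi(\dd)\omega}$, and M\"obius inversion yields
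\begin{equation}\label{euler}
\mu_\omega(1)=\sum_\dd[M[\dd]]\,\nu_{\psi(\dd)\omega}.
\end{equation}

Let $a\in1+mA$. Using the matrix $\diag(1,a)\in\GL_2(K)$, we see that $\beta_{aA}$ is the image of $\beta_A$ under $z\mapsto z/a$. It also equals $[M[a]]\beta_A$. Thus $\nu_\omega$ is invariant under push-forward by $a:M\to M$.

\emph{Step 3: $\nu=\nu_\omega$ is a formal measure on $M_S$.} Let $M^*$ be the $A$-module of continuous linear forms $M\to\F_p$. Consider the functional
$$\ell_1\otimes\dots\otimes\ell_k\longmapsto\int\ell_1\cdots\ell_k\,d\nu$$
on $(M^*)^{\otimes k}$, with tensor products over $\F_p$. It kills $\mathfrak{J}(M^*)^{\otimes k}$, where $\mathfrak{J}\subset A^{\otimes k}$ is the ideal generated by the $a^{\otimes k}-1$, $a\in1+mA$.

A zero of $\mathfrak{J}$ is a tuple of geometric points $t_i$ of $\operatorname{Spec}A$ with $\prod_ia(t_i)=1$ for all such $a$. This forces $m(t_i)=0$, since otherwise some $a$ vanishes at $t_i$. By the Nullstellensatz, $m^N\otimes1\otimes\dots\otimes1\in\mathfrak{J}$ for large $N$. So the integral vanishes whenever some $\ell_i$ is zero on $M[m^N]$. Therefore, on monomials of degree at most $k$ and for large $N$, the measure $\nu$ agrees with its image under a continuous projection $M\to M[m^N]$. These images define the required formal measure. It is invariant under $1+mO_S$, in which $1+mA$ is dense.

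\emph{Step 4: boundedness.} Fix $w\in S$ and a place of $K^s$ above it. Write $O_w=\F_Q[[\varpi]]$. Up to a constant factor, $\partial=d/d\varpi$.

The operator $\Xi=\sum_\dd[M[\dd]]\psi(\dd)$ in (\ref{euler}) satisfies $\Xi^p=1$, because $[M[\dd]]^2=0$ for $\dd\neq A$. Modulo any power of $I$, it is a finite sum. So each moment of $\nu$ is an $\F_p$-linear combination of moments of translates $[y]\mu_{\omega'}(1)$, where $\omega'\in W$ and $y$ has order prime to $S$. For such $y$, the point $e(y)$ is integral and unramified at $w$, so $\partial e(y)$ is integral. By lemma \ref{moments}, the moments $\int e^Nd\nu$ and $\int e^N\partial e\,d\nu$ are bounded at $w$.

Write $M_S=M_w\oplus M'$. For an $\F_p$-valued monomial $\varphi$ on $M'$, the rule $[y+y']\mapsto\varphi(y')[y]$ sends $\nu$ to a formal measure $\nu_\varphi$ on $M_w$. The formal $O_w$-module of $\rho$ has height one. Over $\breve O=\overline{\F}_q[[\varpi]]$ it is therefore isomorphic to the Lubin--Tate module of section \ref{formal}; see \cite{LT,Dr}. This identifies $M_w$ with $V$. We claim that $\nu_\varphi$ is bounded.

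Given $N$, choose a power $b$ of $m$ such that $\nu$ is supported on $M[b]$ modulo $I^{N+2+\deg\varphi}$. Over $\breve O$, the group scheme $\rho[b]$ is the product of its $w$-primary part and a constant group. So the Lubin--Tate coordinate $x$ and the linear factors of $\varphi$ are homomorphisms $\rho[b]\to\mathbb{G}_a$. On $M[b]$ they are thus given by additive polynomials in $e$ with coefficients in $\breve O$. As $\partial\breve O\subset\breve O$, the function $x^N\partial x\cdot\varphi$ agrees on $M[b]$ with a monomial of the same degree of the form $H_1(e)\partial e+H_2(e)$, where $H_i\in\breve O[X]$. The claim follows.

\emph{Step 5: conclusion.} Choose $y_w\in M_w$ for $w\in S$, and put $\nu'=\prod_w([y_w]-1)\nu$. Each $\nu_\varphi$ is invariant under $1+mO_w$. By lemma \ref{rigid}, there is a finite subgroup $H_w\subset M_w$ that supports $([y_w]-1)\nu_\varphi$ for every $\varphi$. Hence $\nu'$ kills every monomial having as a factor a linear form on some $M_w$ that vanishes on $H_w$. It follows that $\nu'$ equals its image under a projection onto $\bigoplus_wH_w$, so $\nu'\in\F_p[M_S]$.

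By (\ref{euler}), the measure $\mu_\omega(1)$ satisfies the hypothesis of lemma \ref{criterion}(2). Finally, $\mu_f=\mu_\omega(1)$ for the differential $\omega$ equal to $df/f$ on $Y_n$ and to $0$ on the other components.
\end{proof}

\subsection{The structure of $J_\Gamma(K^s)_p$}

\begin{thm}\label{main1}
Let $\Gamma$ be $\Gamma(\n)$ or $\Gamma_1(\n)$, or $\Gamma_0(\n)$ with $\n$ cube-free. Every admissible function on $X_\Gamma$ is a modular unit times a $p$-th power, and $J_\Gamma(K^s)_p=(\CC_\Gamma)_p$.
\end{thm}

\begin{proof}
Let $\Gamma^1=\Gamma\cap\SL_2(K)$, choose $\Gamma_n\subset\Gamma^1$, and take $S$ as in theorem \ref{eisenstein}. By strong approximation, the closure of $\Gamma^1$ in $G_S$ is a product $\KK=\prod\KK_w$.

We check that each $\KK_w$ is good. If $w\nmid\n$, it is generated by elementary matrices. Let $w^r\,\|\,\n$ with $r\geq1$. In an adapted basis, $\KK_w$ is the product of its lower unipotent, diagonal and upper unipotent subgroups. The unipotent matrix $\mat{1+x}{y}{-x^2/y}{1-x}$ has diagonal part $\diag(1+x,(1+x)^{-1})$. For $\Gamma(\n)$ and $\Gamma_1(\n)$, taking $y=x\in w^rO_w$ gives the whole diagonal subgroup. For $\Gamma_0(\n)$ with $r\leq2$, taking $y=1$ and $x\in wO_w$ gives a subgroup of index prime to $p$.

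Let $f$ be admissible. By theorem \ref{eisenstein} and lemmas \ref{criterion}(1) and \ref{descent}(2), we have $\mu_f=\EE(\phi)$ with $\phi\in\Sc^\KK$. Since $\mu_f$ has mass $0$, we have $\phi(0)=0$. Then $g_\phi$ is a modular unit on $X_{\Gamma^1}$, and $f=c\,g_\phi h^p$ by lemma \ref{moments}(2). The degree of $X_{\Gamma^1}\to X_\Gamma$ divides $q-1$, so taking norms gives the first assertion.

Now let $x\in J_\Gamma(K^s)$ with $px\in\CC_\Gamma$. Represent $x$ by a divisor $D$ over $K^s$. Then $pD+Z=\dv f$ for a cuspidal divisor $Z$ and an admissible $f$. Writing $f$ as a unit times $h^p$, we see that $D-\dv h$ is supported on the cusps. Thus $x\in\CC_\Gamma$. Induction on the order of a point of $J_\Gamma(K^s)_p$ finishes the proof.
\end{proof}

For the rest of this section, $A=\F_q[T]$ and $P=A^2$. Let $\Delta$ be the Drinfeld discriminant. Taking $a=T$ and dropping a constant factor, we may use $g_u=\Delta^{-1}e_u^{1-q^2}$. For monic $b$, the leading coefficient of $\Phi_b$ is $\Delta^{(|b|^2-1)/(q^2-1)}$. Multiplying the roots of $\Phi_b(X)-e_u$ and of $\Phi_b(X)/X$ gives
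\begin{equation}\label{distribution}
\prod_{bu'=u}g_{u'}=g_u,\qquad\prod_{bu'=0,\ u'\neq0}g_{u'}=b^{1-q^2}.
\end{equation}
Hence $g_\phi$ does not depend on $\epsilon$ in (\ref{gphi}), and it is unchanged when $\phi$ is scaled by $E$. Modulo $p$-th powers, $\phi\mapsto g_\phi$ is a homomorphism.

\begin{thm}\label{main2}
We have $J_0(\n)(K^s)_p=(\CC_\n)_p$ if and only if $\n$ is a prime power or cube-free.
\end{thm}

\begin{proof}
The cube-free case is in theorem \ref{main1}. Assume that $\p^r\,\|\,\n$ with $r\geq3$, and put $\Sigma=O_\p^2-\p O_\p^2$.

\emph{Suppose that $\n=\p^r$}, and let $f$ be admissible on $X_0(\n)$. The previous proof, for $\Gamma(\n)$, gives $\mu_f=\EE(\phi)$ with $\phi$ invariant under $\SL_2(O_w)$ for $w\neq\p$. At these $w$ it is a combination of the functions $1_{w^jO_w^2}$. Scaling each term by $E$, we reduce to $S=\{\p\}$. Since $\phi(0)=0$, we may further assume that $\phi$ is supported on $\Sigma$ and invariant under $\F_q^\times$.

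Let $\gamma\in\Gamma_0(\n)$. Then $\gamma\phi-\phi$ is zero in $\Sc_E$. By (\ref{shell}), it equals $t\,1_\Sigma$ for some $t\in\F_p$. Now $f=c\,g_\phi h^p$ is invariant under $\gamma$, and $g_{1_\Sigma}=\p^{1-q^2}$ by (\ref{distribution}). So $\p^t$ is a $p$-th power in some $K^s(X_n)$, hence in $K^s$. This forces $t=0$. Thus $g_\phi$ is a unit on $X_0(\n)$, and we conclude as before.

\emph{Suppose that a second prime $\q$ divides $\n$.} The following construction is in the style of Kolyvagin's derivative classes; compare also the non-cuspidal points in \cite{NNWZZ}. Choose a nonzero homomorphism $\theta:(A/\p^2)^\times\to\F_p$. Evaluate it on lower right entries in the closure of $\Gamma_0(\n)$ in $\GL_2(O_\p)$. The lower right entry $d$ of a unipotent element satisfies $(d-1)^2\equiv0\bmod\p^3$, so $\theta(d)=0$. The $(q-1)$-th power of an element with eigenvalue $1$ is unipotent. Hence $\theta$ kills the stabilizer of every point of $\Sigma$, and there is a locally constant function $\phi_\p$ on $\Sigma$ with
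$$\gamma\phi_\p=\phi_\p+\theta(\gamma)1_\Sigma.$$
It is invariant under $\F_q^\times$. Let $\phi'$ be the indicator function of $(\q O_\q\times O_\q^\times)\times\prod_{w\neq\p,\q}O_w^2$, and put $\phi=\phi_\p\otimes\phi'$.

The function $1_\Sigma\otimes\phi'$ is the difference of $1_{O_\p^2}\otimes\phi'$, which vanishes at $0$, and its scaling by $\p$. So $g_\phi\circ\gamma/g_\phi$ is a $p$-th power for every $\gamma\in\Gamma_0(\n)$. By Hilbert's theorem 90, some $f=g_\phi h^p$ lies in $K^s(X_0(\n))$. Stabilizers of points of $\Omega$ have order prime to $p$, so $f$ is admissible. Write $\dv f=pD+Z$ with $\deg D=0$. The class of $D$ is torsion, and its $p$-th multiple is cuspidal. It suffices to show that $D$ is not cuspidal, that is, that $\EE(\phi)$ is not the measure of a unit on $X_0(\n)$.

For this we use coefficients $\Z_p$ in section \ref{eis}. The sum defining $\EE$ converges $p$-adically, since its terms of large norm can be grouped into cosets of any finite group of periods. By (\ref{shell}), $\Sc_E$ is a free $\Z_p$-module, so $\EE$ remains injective. Lemma \ref{descent}(2) now holds for all $\KK_w$, because locally constant homomorphisms $\KK_w\to\Z_p$ vanish. The integral van der Put measure of $g_u$ is $(1-q^2)\EE(1_u)$.

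By the proof of theorem \ref{main1}, products of the $g_u$ generate the units of $X_{\Gamma(\n)}$ modulo constants and $p$-th powers. By Nakayama's lemma, the measure of every such unit lies in the image of $\EE$ over $\Z_p$, for $S$ large. Consequently the measure modulo $p$ of any unit on $X_0(\n)$ lies in $\EE(\Sc^\KK)$, where $\KK$ is the closure of $\Gamma_0(\n)\cap\SL_2(A)$ in $G_S$.

Return to coefficients $\F_p$. The space $\Sc^\KK$ maps to zero in
$$\mathcal{Q}=(\Sc_\p/\Sc_\p^{\KK_\p})\otimes\bigotimes_{w\neq\p}\Sc_w.$$
The first factor is graded by the shells, so $\mathcal{Q}$ has a filtration with $\Z^S$-graded quotients, as in lemma \ref{descent}. In one of these quotients, $\phi$ gives a nonzero homogeneous element. Hence $\phi$ is nonzero in $\mathcal{Q}_{E'}$. Being $\F_q^\times$-invariant, it is nonzero in $\mathcal{Q}_E$. By lemma \ref{criterion}(1), $\EE(\phi)\notin\EE(\Sc^\KK)$.
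\end{proof}

\begin{proof}[Proof of Corollary \ref{rational}]
Let $x\in J_0(\n)(K)$ with $px\in\CC(\n)$. It suffices to show that $x\in\CC(\n)$. As $X_0(\n)$ has a rational point, $x$ is represented by a divisor $D$ over $K$. Then $\dv f=pD+Z$ with $f\in K(X_0(\n))$ and $Z$ a rational cuspidal divisor. By theorem \ref{eisenstein}, $\mu_f=\EE(\phi)$ for some $\phi$, so $d(f/g_\phi)=0$.

Let $\KK\subset\GL_2(O_S)$ be the group of matrices that are upper triangular modulo $\n$. It acts on the tower of moduli schemes over $K$ with levels supported on $S$, with quotient $Y_0(\n)$. It permutes the $g_u$ through their indices. Thus $d(f/g_{\kappa\phi})=0$ for all $\kappa\in\KK$, and the class of $\phi$ in $\Sc_E$ is $\KK$-invariant.

Each factor of $\KK$ is good, being generated by elementary matrices and the matrices $\diag(a,1)$ and $\diag(1,a)$. So we may take $\phi\in\Sc^\KK$, and then $g_\phi\in K(X_0(\n))$. Writing $f=c\,g_\phi h^p$, we find that $D-\dv h=(\dv g_\phi-Z)/p$ is a rational cuspidal divisor.
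\end{proof}

\subsection{Proof of lemmas}\label{lemmas}

\begin{proof}[Proof of Lemma \ref{rigid}]
Put $F=\F_Q((\varpi))$ and $\ord\varpi=1$. Recall that Galois acts on $V\cong F/O$ through $O^\times$, and that $F(V_c)$ corresponds to $U_c$ \cite{LT}.

Let $h:V\to\F_p$ be $U_c$-invariant. On $V_j-V_{j-1}$, for $j>c$, it is invariant under translation by $V_{j-c}$. Hence
$$[h]=\lim_j\sum_{y\in V_j}h(y)[y]$$
is a formal measure. It is bounded, because each moment is, up to sign, a coefficient of $\partial H/H$ for a polynomial
$$H=\prod_{y\in V_j}(1-yX)^{h(y)}\in1+XO_{F(V_c)}[X].$$
For $y\in V_j$ we have
\begin{equation}\label{difference}
([y]-1)[h]=\sum_z\bigl(h(z-y)-h(z)\bigr)[z]\in\F_p[V_{j+c}].
\end{equation}
In particular, $[h]=0$ exactly when $h$ is constant. It suffices to prove that $\nu=[h]$ for some $U_c$-invariant $h$.

\emph{Step 1: reduction to $c=1$.} Assume this statement for $c=1$, and suppose that it fails for $c$. The $p$-group $U_1/U_c$ acts on the nonzero space of bounded $U_c$-invariant formal measures modulo the $[h]$. So it has a nonzero fixed vector, represented by some $\nu$. Write $(\sigma-1)\nu=[h_\sigma]$ with $h_\sigma(0)=0$. Then $\sigma\mapsto h_\sigma$ is a cocycle.

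Let $\pi=[\varpi^c]$, and define $\pi^*[y]=\sum_{\pi(z)=y}[z]$. If $s$ is an additive section of $\pi$, then $V=V_c\oplus s(V)$ and $\pi^*\nu=[V_c]\,s_*\nu$. So $\pi^*$ is well defined and injective on formal measures. Also $\pi^*[h]=[h\circ\pi]$. It preserves boundedness, as one sees by expanding in $1/X$ the identity
$$\sum_{\pi(z)=y}\frac{\partial z}{X-z}=\frac{\partial y-(\partial\pi)(X)}{\pi(X)-y}.$$

The functions $h_\sigma\circ\pi$ vanish on $V_c$, and $U_1/U_c$ acts freely on $(V-V_c)/U_c$. So this cocycle is a coboundary, and some $\pi^*\nu-[h]$ is $U_1$-invariant. By the case $c=1$, we get $\pi^*\nu=[h']$. As $\pi^*\nu$ is invariant under translation by $V_c$, (\ref{difference}) shows that $h'=h''\circ\pi$. Hence $\nu=[h'']$, a contradiction.

\emph{Step 2: the poles are simple.} Let $c=1$. Choose a basis $\lambda_0,\lambda_1,\dots$ of $V$ over $\F_Q$ with $[\varpi]\lambda_0=0$ and $[\varpi]\lambda_{j+1}=\lambda_j$. The differentials $\eta_N=\int x^{N-1}dx\,d\nu$ are defined over $F(V_1)=\F_Q((\lambda_0))$, and their pole orders are bounded. Since $\nu$ has coefficients in $\F_p$, the Cartier operator sends $\eta_{pN}$ to $\eta_N$. It turns a pole of order $1+l$ into one of order at most $1+l/p$. So all these poles are at most simple. As $d\varpi/\varpi=-d\lambda_0/\lambda_0$, we obtain
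\begin{equation}\label{simple}
\ord\int H(x)\,\partial x\,d\nu\geq-1\qquad\text{for all }H\in O[X].
\end{equation}

From now on we allow coefficients in $\F_Q$. Let $y_j:V\to\F_Q$ be the coordinates in the basis $(\lambda_j)$. A product $y_{j_1}\cdots y_{j_k}$ has \emph{weight} $j_1+\dots+j_k$. For $k\geq0$ put
$$t=\Bigl\lfloor\frac{k}{Q-1}\Bigr\rfloor,\qquad s=(Q-1)(t+1)-k\in[1,Q-1],$$
$$Y_k=(y_0\cdots y_{t-1})^{Q-1}y_t^{Q-1-s},\qquad h_k=y_t^s\,1_{V_{t+1}}.$$
Among products of $k$ coordinates with all exponents less than $Q$, the product $Y_k$ is the only one of least weight. The function $h_k$ is $U_1$-invariant and supported on $V_{t+1}-V_t$. The measure $[h_k]$ takes the value $\pm1$ on $Y_k$, and kills all other products of at most $k$ coordinates.

\emph{Claim.} Let $\nu$ be $U_1$-invariant and satisfy (\ref{simple}). If $\nu$ kills all products of fewer than $k$ coordinates, then it kills all products of $k$ coordinates other than $Y_k$.

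Granting the claim, we subtract multiples of $[h_0],[h_1],\dots$ in turn. This preserves (\ref{simple}) and gives $\nu=[\sum_kc_kh_k]$. An $\F_p$-linear retraction $\F_Q\to\F_p$ then finishes the proof.

\emph{Step 3: bounding the indices.} To prove the claim, let $k\geq1$, and let $L$ be the linear form given by $\nu$ on homogeneous polynomials of degree $k$ in the $y_j$. It is nonzero on only finitely many products. It kills the multiples of each $y_j^Q$, because $y_j^Q=y_j$ on $V$. Assume that $L\neq0$, and let $\tau$ be the largest weight on which it is nonzero.

Put $x_i=[\varpi^i]x=\sum_j\lambda_jy_{i+j}$. Differentiating $x_{i+1}=\varpi x_i+x_i^Q$ gives $\partial x_{i+1}=\varpi\,\partial x_i+x_i$. Hence
$$\partial x=-\sum_{i\geq0}\varpi^{-i-1}x_i.$$
Moreover,
$$\ord\lambda_j=\frac{1}{Q^j(Q-1)}\geq\frac1{Q-1}-\frac jQ.$$
Consider $\int x_{j_1}\cdots x_{j_k}d\nu$, where $j_1+\dots+j_k=\tau-l$. It vanishes if $l<0$, and equals $\lambda_0^kL(y_{j_1}\cdots y_{j_k})$ if $l=0$. If $l>0$, its valuation is at least $\frac k{Q-1}-\frac lQ$.

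Suppose that $y_{j_1}\cdots y_{j_k}$ has weight $\tau$ and is not killed by $L$. Then
$$\int x_{j_2}\cdots x_{j_k}\,\partial x\,d\nu=-\sum_{i=0}^{j_1}\varpi^{-i-1}\int x_ix_{j_2}\cdots x_{j_k}\,d\nu.$$
The term $i=j_1$ has valuation $\frac k{Q-1}-j_1-1$. The valuation of each other term is larger by at least $(j_1-i)(1-1/Q)$. So (\ref{simple}) forces $j_1\leq t$. By symmetry, all $j_i\leq t$.

\emph{Step 4: using the invariance.} Let $L_\tau$ be the weight $\tau$ part of $L$. By step 3, it factors through the degree $k$ part of
$$\Lambda=\F_Q[y_0,\dots,y_t]/(y_0^Q,\dots,y_t^Q),$$
where $y_j$ maps to $0$ for $j>t$. Taking the coefficient of $(y_0\cdots y_t)^{Q-1}$ in a product defines a perfect pairing on $\Lambda$. So $L_\tau$ is the pairing with a unique homogeneous polynomial $G$ of degree $s<Q$.

Multiplication by $1+a\varpi$ induces the substitution $\sigma_a:y_j\mapsto y_j+ay_{j+1}$. Let $Y$ be a product of $k$ coordinates of weight $\tau-l$, with $1\leq l\leq Q-1$. Then $L(\sigma_aY)$ is a polynomial in $a$ of degree at most $l$, and it is constant on $\F_Q$. So its term of degree $l$, which is $L_\tau(\sigma_aY)$, vanishes. Thus, for an indeterminate $a$,
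$$L_\tau\circ\sigma_a\equiv L_\tau\pmod{a^Q}.$$
The unipotent substitution $\sigma_a$ preserves the pairing on $\Lambda$, so $\sigma_aG\equiv G\pmod{a^Q}$. But $\sigma_aG$ has degree at most $s<Q$ in $a$. Hence $\sigma_aG=G$ identically.

The polynomial function $G$ on $V_{t+1}\otimes_{\F_Q}\overline{\F}_Q$ is therefore invariant under all products of elements $1+a\varpi$, $a\in\overline{\F}_Q$. These products are all the polynomials in $\varpi$ with constant term $1$. They act transitively on each hyperplane $y_t=\text{const.}\neq0$. So $G$ is a multiple of $y_t^s$, and $L_\tau$ is supported on $Y_k$. Since $Y_k$ has the least possible weight, $L=L_\tau$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cohomology}]
The module $\Sc_E$ is a direct summand of $\Sc_{E'}$. Write $E'=E_w\times b^{\Z}$, where $E_w$ consists of the elements that are units at $w$. By lemma \ref{descent}(1), the $G_w$-module $\Sc_{E_w}$ is a direct sum of copies of $\Sc_w$, and
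$$0\to\Sc_{E_w}\xrightarrow{\,b-1\,}\Sc_{E_w}\to\Sc_{E'}\to0$$
is exact. The Mayer--Vietoris sequence for the action of $G_w$ on its Bruhat--Tits tree shows that its cohomology commutes with direct sums. So it suffices to prove that $H^i(G_w,\Sc_w)=0$ for $i\leq2$.

Evaluation at $0$ gives an exact sequence $0\to\Sc_w^\circ\to\Sc_w\to\F_p\to0$, with $\Sc_w^\circ=C_c^\infty(N_w\backslash G_w)$. The quotient of the tree by $N_w$ is a line. Its $j$-th vertex has stabilizer $w^jO_w$, and so does the edge joining it to the $(j-1)$-th vertex. By Shapiro's lemma, the Mayer--Vietoris maps for $\Sc_w^\circ$ are, up to signs, the endomorphisms $1-\mathrm{res}$ of
$$\bigoplus_{j\in\Z}H^i(w^jO_w,\F_p),$$
where $\mathrm{res}$ is restriction from $w^jO_w$ to $w^{j+1}O_w$. For $i>0$, restriction is locally nilpotent, so $1-\mathrm{res}$ is bijective. For $i=0$, it is injective with cokernel $\F_p$. Hence $H^1(G_w,\Sc_w^\circ)=\F_p$, and the other cohomology groups of $\Sc_w^\circ$ vanish.

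Clearly $\Sc_w^{G_w}=0$. So the connecting map $\F_p\to H^1(G_w,\Sc_w^\circ)$ is bijective, and $H^i(G_w,\Sc_w)\cong H^i(G_w,\F_p)$ for $i\geq1$. For $i=1$ this is zero, as $G_w$ is perfect. By Moore's theorem \cite{Mo}, the kernel of the universal topological central extension of $\SL_2(K_w)$ is the group of roots of unity in $K_w$. Its order is prime to $p$, so $H^2(G_w,\F_p)=0$.
\end{proof}

\end{document}
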